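\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathbf M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\im}{\operatorname{Im}}

\title{Szeg\H o's theorem for quasiconformal arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\lambda_n(\mu,z_0)$ be the Christoffel function of a finite measure $\mu$ on a Jordan arc $\Gamma$ at a point $z_0\in\C\cup\{\infty\}$ off the arc. For $C^{1+}$-arcs, Buchecker, extending work of Widom, showed that $\lambda_n(\mu,z_0)$ divided by its exponential rate converges to an explicit multiple of the Szeg\H o integral of $\mu$. We extend this theorem to quasiconformal arcs whose blow-ups converge in distribution. Such arcs may have no tangent anywhere. The limit acquires a new factor, given by an extremal problem for entire functions, and we also obtain asymptotics of the minimizing polynomials. A version along subsequences holds on every quasiconformal arc for most degrees. On every self-similar quasiconformal arc other than a segment, such as von Koch's, the limit exists and the new factor exceeds one. Finally, we construct a quasiconformal arc on which the limit fails to exist for every measure in the Szeg\H o class.
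\end{abstract}

\section{Introduction}
For a finite positive measure $\mu$ with compact support in $\C$ and $z_0\in\C$, the $n$-th \emph{Christoffel function} is
\[
\lambda_n(\mu,z_0)=\min\Big\{\int|P|^2d\mu:\ \deg P\le n,\ P(z_0)=1\Big\}.
\]
As in \cite{BEZ,Buc}, we allow $z_0=\infty$, in which case the minimum is taken over monic polynomials of degree $n$. If the support is infinite, there is a unique \emph{minimizing polynomial} $P_{n,\mu,z_0}$.

On the unit circle, the asymptotics of $\lambda_n$ are given by Szeg\H o's theorem \cite{Sim}. Widom \cite{Wid} treated $z_0=\infty$ for absolutely continuous Szeg\H o measures on systems of $C^{2+}$-curves and arcs. Buchecker \cite{Buc} treated all finite measures on a $C^{1+}$-arc and all $z_0$ off the arc. Other norms are studied in \cite{BEZ} for $C^{1+}$-curves and in \cite{BERW} for analytic arcs. In all these results the set looks like a line at small scales, and the limit comes from an extremal problem in a Hardy space. For quasiconformal arcs and curves, Andrievskii \cite{And} determined the Chebyshev norms up to bounded factors; see also \cite{AN}. We know of no earlier result that gives the limit on an arc without tangents. In this paper we compute it for a large class of such arcs, and we show that it does not exist in general.

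We begin with notation. Throughout, $\Gamma$ is a \emph{quasi-arc}, that is, the image of $[-1,1]$ under a quasiconformal homeomorphism of $\C$. Equivalently \cite{Ric}, the diameter of every subarc is at most a constant times the distance between its endpoints. Smooth arcs, polygonal arcs and the von Koch arc are examples. Let $\Phi$ map $\Omega=\overline\C\setminus\Gamma$ conformally onto $\{|w|>1\}$ with $\Phi(\infty)=\infty$ and $\Phi'(\infty)>0$. Put $C(\Gamma,z_0)=1/\Phi(z_0)$ for finite $z_0\in\Omega$ and $C(\Gamma,\infty)=1/\Phi'(\infty)$. The \emph{Widom factor} is
\[
W_{2,n}(\mu,z_0)=|C(\Gamma,z_0)|^{-n}\lambda_n(\mu,z_0)^{1/2}.
\]
Let $\HH$ be the upper half-plane, $\T=\R/2\pi\mathbb Z$ and $dm=d\theta/2\pi$. The map
\[
\gamma(\xi)=\Phi^{-1}(e^{-i\xi})
\]
is continuous on $\overline\HH$. The preimages of the endpoints split $\T$ into two open intervals $J_+$ and $J_-$, one for each side of $\Gamma$. Let
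\[
dm_z=\pi_z\,dm,\qquad \pi_z(\theta)=\frac{|\Phi(z)|^2-1}{|\Phi(z)-e^{-i\theta}|^2},\qquad \pi_\infty=1.
\]
Harmonic measure is $\omega_z=\omega_z^++\omega_z^-$, where $\omega_z^\pm$ is the image of $m_z|_{J_\pm}$ under $\gamma$. For $\theta\in J_\pm$, let $r_z(\theta)\ge1$ be the density at $\gamma(\theta)$ of the absolutely continuous part of $\omega_z$ with respect to $\omega_z^\pm$. Note that $\int r_z\,dm_z\le2$. Given the Lebesgue decomposition $\mu=f_{z_0}d\omega_{z_0}+\mu_s$, put
\begin{equation}\label{nu}
\nu(\mu,z_0)=\exp\Big(\int_\Gamma\log f_{z_0}\,d\omega_{z_0}+\int_\T\log r_{z_0}\,dm_{z_0}\Big).
\end{equation}
The \emph{Szeg\H o condition} $\nu(\mu,z_0)>0$ does not depend on $z_0$. In this notation, \cite[Theorem 1.1]{Buc} says that $W_{2,n}(\mu,z_0)^2\to\nu(\mu,z_0)$ on $C^{1+}$-arcs.

A polynomial of degree $n$ resolves $\Gamma$ down to pieces of harmonic measure $1/n$, so we record what $\Gamma$ looks like at that scale. For a map $\Xi$, $x\in\R$ and $t>0$, set
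\[
\Xi_{x,t}(\xi)=\frac{\Xi(x+t\xi)-\Xi(x)}{\Xi(x+it)-\Xi(x)},\qquad \tau_x\Xi=\Xi_{x,1},\qquad \delta_t\Xi=\Xi_{0,t}.
\]
Give $C(\overline\HH)$ the topology of locally uniform convergence, and let $\theta$ have law $m$. We say that $\Gamma$ has the \emph{scenery} $(Q_\theta)_{\theta\in\T}$ along an infinite set $\Lambda\subset\N$ if the law of $(\theta,\gamma_{\theta,1/n})$ converges weakly to $dm(\theta)\,dQ_\theta$ as $n\to\infty$ in $\Lambda$. We will see that every infinite set has a subset along which there is a scenery. Moreover, almost every $Q_\theta$ is \emph{stationary}, that is, invariant under all $\tau_x$, and is carried by conformal maps $\Psi$ of $\HH$.

We call $\Psi$ \emph{flat} if $\Psi(\xi)=-i\xi$, and \emph{degenerate} if every limit point of $\delta_L\Psi$ as $L\to\infty$ is the inverse of a polynomial. A scenery is \emph{regular} if, for a.e.\ $\theta$, $Q_\theta$-almost every degenerate $\Psi$ is flat.

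Next comes the extremal problem. Let $g_\Psi=\im\Psi^{-1}$ on $\Psi(\HH)$ and $g_\Psi=0$ elsewhere. A function $F$ on $\overline\HH$ is \emph{admissible} for $\Psi$ if, for some entire function $u$ and some constants $C,k$,
\begin{equation}\label{adm}
F(\xi)=e^{i\xi}u(\Psi(\xi)),\qquad |u(z)|\le C(1+|z|)^ke^{g_\Psi(z)}\quad(z\in\C).
\end{equation}
The \emph{mean value} $\M b$ of a function on $\R$ is the common limit of $L^{-1}\int_0^Lb\,dx$ as $L\to\pm\infty$, if it exists. For a stationary law $Q$ we define
\begin{equation}\label{cell}
\cE(Q)=\inf\ \EE\log\M|F|^2\ \ge0.
\end{equation}
The infimum is over all random pairs $(\Psi,F)$ such that $\Psi$ has law $Q$, the joint law is invariant under $(\Psi,F)\mapsto(\tau_x\Psi,F(x+\cdot))$ for all $x$, and almost surely $F$ is admissible with $\M F=1$ and $\M|F|^2<\infty$. Here $u$ takes the place of a polynomial and $\M F$ that of its leading coefficient. If $Q$ is concentrated on the flat map, then $u(z)=e^z$ shows that $\cE(Q)=0$.

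\begin{theorem}\label{thm1}
Let $\Gamma$ be a quasi-arc with a regular scenery $(Q_\theta)$ along $\Lambda$. Then $\theta\mapsto\cE(Q_\theta)$ is integrable, and for every finite positive measure $\mu$ on $\Gamma$ and every $z_0\in\Omega$,
\begin{equation}\label{main}
\lim_{n\in\Lambda}W_{2,n}(\mu,z_0)^2=\nu(\mu,z_0)\exp\Big(\int_\T\cE(Q_\theta)\,dm_{z_0}(\theta)\Big).
\end{equation}
\end{theorem}

The same quantity governs the minimizing polynomials.

\begin{theorem}\label{thm2}
Suppose in addition that $\mu$ satisfies the Szeg\H o condition. Let $F_{\mu,z_0}$ be the outer function in $\Omega$ with $F_{\mu,z_0}(z_0)=1$ for which $|F_{\mu,z_0}\circ\gamma|^2$ is a constant multiple of $e^{-\cE(Q_\theta)}/((f_{z_0}\circ\gamma)\,r_{z_0})$ on $\T$. Then, locally uniformly in $\Omega$,
\[
\lim_{n\in\Lambda}\frac{P_{n,\mu,z_0}(z)}{C(\Gamma,z_0)^n\,\Phi(z)^n}=F_{\mu,z_0}(z).
\]
\end{theorem}

The regularity hypothesis is automatic for the full sequence of degrees, and it holds for most degrees on every quasi-arc.

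\begin{proposition}\label{prop}
Let $\Gamma$ be a quasi-arc.
\begin{enumerate}[label=(\roman*)]
\item A scenery along $\N$ is always regular.
\item If $\Gamma$ is rectifiable, it has a scenery along $\N$, concentrated on the flat map.
\item For every $\eta>0$ there is a set $\Lambda_\eta\subset\N$ of lower logarithmic density at least $1-\eta$ such that every scenery along a subset of $\Lambda_\eta$ is regular.
\end{enumerate}
\end{proposition}

By (ii), Theorem \ref{thm1} contains \cite[Theorem 1.1]{Buc}. By (iii), it describes all limit points of the Widom factors along $\Lambda_\eta$, for every quasi-arc.

We call $\Gamma$ \emph{self-similar} if it is a finite union of images of itself under contracting similarities. For such arcs no hypothesis on sceneries is needed.

\begin{theorem}\label{thm3}
Let $\Gamma$ be a self-similar quasi-arc other than a segment, for instance the von Koch arc. Then $\Gamma$ has a scenery along $\N$, and $r_{z_0}=1$ a.e. There are constants $\kappa_+,\kappa_->1$, depending only on $\Gamma$, such that for every finite positive measure $\mu$ on $\Gamma$ and every $z_0\in\Omega$,
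\[
\lim_{n\to\infty}W_{2,n}(\mu,z_0)^2=\kappa_+^{\,\omega_{z_0}^+(\Gamma)}\,\kappa_-^{\,\omega_{z_0}^-(\Gamma)}\exp\Big(\int_\Gamma\log f_{z_0}\,d\omega_{z_0}\Big).
\]
\end{theorem}

One might now hope that the limit exists on every Jordan arc. This is false.

\begin{theorem}\label{thm4}
There is a quasi-arc $\Gamma$ such that $W_{2,n}(\mu,z_0)$ does not converge for any $z_0\in\Omega$ and any measure $\mu$ on $\Gamma$ satisfying the Szeg\H o condition.
\end{theorem}

We do not treat sceneries that are not regular or arcs that are not quasi-arcs, and we have no closed form for $\kappa_\pm$.

The proofs in \cite{Wid,Buc} use Faber polynomials as trial functions. We instead blow up the orthogonal polynomials together with their functions of the second kind, and pair the limits. This follows the oscillating test function method of Murat and Tartar, in the stationary form used in stochastic homogenization \cite{JKO}. Sceneries are borrowed from fractal geometry \cite{BF,Hoc}, and the use of ergodic theory for harmonic measure on self-similar sets goes back to Carleson \cite{Car}. Lemma \ref{geom}(iii) is a simple relative of the theorem in \cite{BCGJ}. The arc in Theorem \ref{thm4} is taken from Rohde's family of snowflakes \cite{Roh}.

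Section 2 contains the geometric estimates, a bound for the functions of the second kind and the pairing lemma. The results above are proved in Section 3.

\section{Estimates}
We use two standard facts about $K$-quasiconformal homeomorphisms $h$ of $\C$; see \cite[Chapter 3]{AIM}. They are \emph{quasisymmetric}: if $|a-b|=s|a-c|$, then
\[
|h(a)-h(b)|\le C_K\max(s^K,s^{1/K})\,|h(a)-h(c)|.
\]
Also, those normalized at two points form a compact family.

Write $\Gamma=\chi([-1,1])$ with $\chi$ $K$-quasiconformal. The cosine maps $\HH/2\pi\mathbb Z$ conformally onto $\C\setminus[-1,1]$. Hence
\[
\gamma=\chi\circ\cos\circ\,\varphi,
\]
where $\varphi$ is a $K$-quasiconformal self-map of $\HH$ commuting with translation by $2\pi$. Extending $\varphi$ by reflection extends $\gamma$ to $\C$. We take $J_+=\varphi^{-1}((0,\pi))$ and $J_-=\varphi^{-1}((-\pi,0))$.

The involution $\xi^*=\varphi^{-1}(-\varphi(\xi))$ is $K^2$-quasiconformal and satisfies $\gamma(\xi^*)=\gamma(\xi)$. It exchanges the two half-planes and also $J_+$ and $J_-$, and it is decreasing on $\R$. Put
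\[
a(\theta)=-\frac{d\theta^*}{d\theta},\qquad T_1=\{a=0\},\qquad T_2=\{0<a<\infty\},
\]
as subsets of $J_+\cup J_-$. Then $T_1\cup T_2$ has full measure, and $r_z=1$ a.e.\ on $T_1$. The involution maps $T_2$ onto itself, with $dm(\theta^*)=a\,dm(\theta)$ there. If $\theta\in T_1$, then $\theta^*\notin T_1\cup T_2$.

Let $\cS$ be the set of restrictions to $\overline\HH$ of $K^2$-quasiconformal homeomorphisms $\Psi$ of $\C$ that are conformal in $\HH$ and satisfy $\Psi(0)=0$, $\Psi(i)=1$. This set is compact and invariant under $\tau_x$ and $\delta_L$. Put $\alpha=K^{-2}$ and fix an integer $N\ge2/\alpha$. For $\Psi\in\cS$,
\begin{equation}\label{growth}
C^{-1}|\xi|^\alpha\le|\Psi(\xi)|\le C|\xi|^{1/\alpha}\qquad(|\xi|\ge1).
\end{equation}
Let $\cP$ be the set of $\Psi\in\cS$ whose inverse is a polynomial. By \eqref{growth} the degrees are bounded, so $\cP$ is closed.

The cosine is conformal at $\varphi(\theta)$ for $\theta\in J_\pm$. Therefore, if $\theta_j\to\theta\in J_\pm$ and $t_j\to0$, a subsequence of $\gamma_{\theta_j,t_j}$ converges locally uniformly in $\C$ to a homeomorphism whose restriction lies in $\cS$. Thus sceneries exist along subsequences and are carried by $\cS$. They are stationary because $\tau_x\gamma_{\theta,1/n}=\gamma_{\theta+x/n,1/n}$.

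Let $g=\log|\Phi|$, extended by zero on $\Gamma$. Thus $g(\gamma(\xi))=\im\xi$ on $\overline\HH$.

\begin{lemma}\label{geom}
\begin{enumerate}[label=(\roman*)]
\item If $0<t\le1$ and $\theta,x$ both lie in $\overline{J_+}$ or both in $\overline{J_-}$, then
\[
\frac{t|\gamma'(\theta+it)|}{|\gamma(\theta+it)-\gamma(x)|}\le C\Big(1+\frac{|x-\theta|}t\Big)^{-\alpha}.
\]
\item If $\theta\in\R$, $t>0$, $|\xi|\le R$ and $\im\xi\le0$, then $g(\gamma(\theta+t\xi))\le C_R|(\theta+t)^*-\theta^*|$.
\item If $\theta\in T_2$, then $\gamma_{\theta,t}$ tends to the flat map as $t\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Koebe's theorem, $t|\gamma'(\theta+it)|\le4\operatorname{dist}(\gamma(\theta+it),\Gamma)$. This settles the case of bounded $|x-\theta|/t$. For $b,b'$ both in $[0,\pi]$ or both in $[-\pi,0]$, and for bounded $\zeta$, we have
\[
|\cos b'-\cos b|\ge c|b'-b|(|b'-b|+|\sin b|),\qquad |\cos(b+\zeta)-\cos b|\le C|\zeta|(|\zeta|+|\sin b|).
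\]
Together with the quasisymmetry of $\varphi$ and $\chi$, this gives
\[
|\gamma(\theta+it)-\gamma(\theta)|\le C(t/|x-\theta|)^\alpha|\gamma(x)-\gamma(\theta)|\qquad\text{for }|x-\theta|\ge t.
\]
The case of large $|x-\theta|/t$ follows from Koebe's bound and the triangle inequality.

(ii) The left-hand side equals $\im(\theta+t\xi)^*\le|(\theta+t\xi)^*-\theta^*|$, and the involution is quasisymmetric.

(iii) Let $t_j\to0$. The $K^2$-quasiconformal maps $\iota_j(\xi)=((\theta+t_j\xi)^*-\theta^*)/t_j$ converge to $-a(\theta)x$ on $\R$. Along a subsequence, $\iota_j\to\iota$ and $\gamma_{\theta,t_j}\to\Psi$, where both limits are homeomorphisms of $\C$. Each $\gamma_{\theta,t_j}\circ\iota_j^{-1}$ is holomorphic in $\HH$, and hence so is $\Xi=\Psi\circ\iota^{-1}$. The map that equals $\Psi(\xi)$ on $\overline\HH$ and $\Xi(-a(\theta)\xi)$ on the lower half-plane is continuous and injective. By Morera's theorem it is entire, so it is affine.
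\end{proof}

From now on we assume $\Phi'(\infty)=1$, which can be arranged by a dilation. Let $\mu$ have infinite support in $\Gamma$, and write $W_n=W_{2,n}(\mu,\infty)$. The orthonormal polynomials are $p_n(z)=z^n/W_n+\dots$. Define
\[
C_n(z)=\frac1i\int\frac{\overline{p_n(\zeta)}}{\zeta-z}\,d\mu(\zeta),\qquad F_n(\xi)=e^{in\xi}p_n(\gamma(\xi)),\qquad G_n(\xi)=e^{-in\xi}C_n(\gamma(\xi))\gamma'(\xi).
\]
By orthogonality, $C_n(z)=iW_nz^{-n-1}+\dots$ at infinity. So $F_n$ and $G_n$ are holomorphic and $2\pi$-periodic in $\HH$, with
\[
F_n(i\infty)=1/W_n,\qquad G_n(i\infty)=W_n.
\]

\begin{lemma}\label{second}
Let $A=8N$. For $n\ge A$ and $t\ge A/n$, we have $\int_\T|G_n(\theta+it)|\,dm(\theta)\le C\mu(\Gamma)^{1/2}$.
\end{lemma}
\begin{proof}
The integral decreases in $t$, so let $t=A/n$. Write $\|\cdot\|$ for the $L^1(m)$-norm on the line $\im\xi=t$. The functions $Y_j=(C_n^{(j)}\circ\gamma)(\gamma')^{j+1}$ are periodic and $O(e^{-n\im\xi})$. Hence the norm of $Y_j'$ on the line $\im\xi=t+s$ is at most $e^{-ns}\|Y_j'\|$. Integrating over $s>0$ gives $n\|Y_j\|\le\|Y_j'\|$.

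Now $Y_j'=Y_{j+1}+(j+1)Y_j\gamma''/\gamma'$. Since $\gamma$ is univalent in discs of radius $t$ centred on our line, $|\gamma''/\gamma'|\le4/t$ there. By the choice of $A$, it follows that $\|Y_j\|\le(2/n)\|Y_{j+1}\|$ for $j<N$. Finally, Lemma \ref{geom}(i), applied on each of $J_\pm$, gives
\[
\|Y_{N-1}\|\le(N-1)!\int\!\!\int_\T\frac{|\gamma'(\theta+it)|^N}{|\gamma(\theta+it)-\zeta|^N}\,dm(\theta)\,|p_n(\zeta)|\,d\mu(\zeta)\le Ct^{1-N}\mu(\Gamma)^{1/2}.
\]
Therefore $\|G_n\|=e^A\|Y_0\|\le C\mu(\Gamma)^{1/2}$.
\end{proof}

We say that $b$ has \emph{bounded averages} if $\sup_{L\ge1}L^{-1}\int_{-L}^L|b|\,dx<\infty$. Suppose that $b$ also has a mean value. Approximation by step functions then shows that
\begin{equation}\label{avg}
\int_\R b(Lx)k_L(x)\,dx\to\M b\int_\R k\,dx\qquad(L\to\infty)
\end{equation}
whenever continuous functions $k_L$ converge locally uniformly to $k$ and $|k_L(x)|\le C/(1+x^2)$. We say that $F$ \emph{tends to} $F_\infty$ if $F(L\xi)\to F_\infty$ locally uniformly in $\HH$ as $L\to\infty$. By \eqref{avg}, the Poisson integral of such a function $b$ tends to $\M b$.

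The next lemma is the local form of the identity $\int P\,\overline{p_n}\,d\mu=W_n$, which holds for monic $P$ of degree $n$.

\begin{lemma}\label{pair}
Suppose that $\Psi\in\cS$ is not degenerate. Let $F$ be admissible for $\Psi$, with $u$ as in \eqref{adm}. Let $G$ be holomorphic and polynomially bounded in $\{\im\xi>B\}$ for some $B\ge1$. Assume that $F$ and $G$ tend to $F_\infty$ and $G_\infty$. Define $H$ by $H(\Psi(\xi))\Psi'(\xi)=e^{i\xi}G(\xi)$, and assume that
\begin{equation}\label{dual}
H^{(N-1)}(z)=\frac{(N-1)!}{2\pi i}\int_\R\frac{q(x)\,dx}{(\Psi(x)-z)^N}\qquad(g_\Psi(z)>B).
\end{equation}
If $q$ and $b=q\cdot(u\circ\Psi)$ have bounded averages and $b$ has a mean value, then $\M b=F_\infty G_\infty$.
\end{lemma}
\begin{proof}
Put
\[
\mathcal C_q(z)=\frac1{2\pi i}\int_\R\Big(\frac{z-1}{\Psi(x)-1}\Big)^{N-1}\frac{q(x)\,dx}{\Psi(x)-z},
\]
and define $\mathcal C_b$ in the same way. By \eqref{growth}, these functions are locally integrable, and the integrals of their moduli over $\{|z|<R\}$ grow at most polynomially in $R$. By \eqref{dual}, $H-\mathcal C_q$ is a polynomial on $\{g_\Psi>B\}$. We use this to extend $H$ to $\C$.

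Then $\bar\partial(uH)=u\,\bar\partial\mathcal C_q=\bar\partial\mathcal C_b$, so $uH-\mathcal C_b$ is entire. On $\{g_\Psi\le B\}$ the function $u$ is polynomially bounded. On $\{g_\Psi>B\}$ we have $(uH)\circ\Psi=FG/\Psi'$, which is polynomially bounded by \eqref{growth} and Koebe's distortion theorem. Hence $uH-\mathcal C_b$ is a polynomial. For a sufficiently large $M\ge N$ we obtain
\[
\frac{d^{M-1}}{dz^{M-1}}\Big[(FG)(\Psi^{-1}(z))\,(\Psi^{-1})'(z)\Big]=\frac{(M-1)!}{2\pi i}\int_\R\frac{b(x)\,dx}{(\Psi(x)-z)^M}.
\]
This identity persists when $\Psi,F,G,b$ are replaced by $\delta_L\Psi,F(L\,\cdot),G(L\,\cdot),b(L\,\cdot)$. Choose $L\to\infty$ along a sequence such that $\delta_L\Psi\to\Psi_\infty\notin\cP$. By \eqref{avg} and the residue theorem, for $z\in\Psi_\infty(\HH)$,
\[
F_\infty G_\infty\,(\Psi_\infty^{-1})^{(M)}(z)=\M b\cdot\frac{(M-1)!}{2\pi i}\int_\R\frac{dx}{(\Psi_\infty(x)-z)^M}=\M b\cdot(\Psi_\infty^{-1})^{(M)}(z).
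\]
Since $\Psi_\infty^{-1}$ is not a polynomial, the claim follows.
\end{proof}

\section{Proofs}
\begin{proof}[\textbf{Proof of Theorems \ref{thm1} and \ref{thm2}}]
In the first six steps, $z_0=\infty$ and $\mu$ satisfies the Szeg\H o condition. Put $v=(f_\infty\circ\gamma)r_\infty$. Then $v$ and $\log v$ are in $L^1(m)$, and the pullback $\mu^\pm$ of $\mu$ to $\overline{J_\pm}$ has absolutely continuous part $v\,dm$. It suffices to show that every subsequence of $\Lambda$ has a further subsequence along which the assertions hold, so we pass to subsequences freely.

\medskip\noindent\emph{1. Step: Blow-up.}
Let $D$ be the periodic outer function in $\HH$ with $|D|^2=v$ on $\R$. Each side of $\Gamma$ contributes at most $1$ to $\int|F_n|^2v\,dm$, so
\begin{equation}\label{H2}
\int_\T|(DF_n)(\theta+it)|^2\,dm\le2\qquad(t\ge0).
\end{equation}
By this bound and Lemma \ref{second}, we may assume that $W_n\to W\in(0,\infty)$. Since $\log^+|F_n|\le\log^+|DF_n|+\log^+|1/D|$, the functions $\log^+|F_n(\cdot+it)|$ are uniformly integrable over all $n$ and $t$.

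Let $h_{n,M,\lambda}$ be harmonic in the Jordan domain $\{g<M/n\}$ with boundary values $(\log|p_n|-\lambda)^+$. Then $\log|p_n|\le\lambda+h_{n,M,\lambda}$ in this domain. The flux of $h_{n,M,\lambda}$ through each level curve of $g$ is zero, so its mean over $\gamma(\T+it)$ is constant for $0\le t\le M/n$. Therefore
\begin{equation}\label{bal}
\int_\T h_{n,M,\lambda}\circ\gamma\,dm=\int_\T\big(\log|F_n(\theta+iM/n)|+M-\lambda\big)^+dm\le\varepsilon_M(\lambda),
\end{equation}
where $\varepsilon_M(\lambda)$ is finite and tends to zero as $\lambda\to\infty$.

Let $\theta$ have law $m$, put $\rho=\gamma(\theta+i/n)-\gamma(\theta)$, and consider the random functions
\begin{gather*}
\Psi_n=\gamma_{\theta,1/n},\qquad u_n(z)=e^{in\theta}p_n(\gamma(\theta)+\rho z),\qquad \tilde F_n(\xi)=F_n(\theta+\xi/n)=e^{i\xi}u_n(\Psi_n(\xi)),\\
\tilde G_n(\xi)=G_n(\theta+\xi/n),\qquad F_n^*(\xi)=1_{T_2}(\theta)\,F_n(\theta^*+\xi/n).
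\end{gather*}
We claim that their laws are tight for locally uniform convergence. Fix $R$. By Lemma \ref{geom}(ii) and the finiteness of $a$, there is an $M$ such that, for all large $n$, the disc $\gamma(\theta)+\rho\{|z|\le2R\}$ lies in $\{g<M/n\}$ with probability close to one. Harnack's inequality then gives $\log|u_n|\le3h_{n,M,0}(\gamma(\theta))$ on $\{|z|\le R\}$. By \eqref{bal}, $u_n$ is tight on $\C$, and hence $\tilde F_n$ is tight on $\overline\HH$. So is $F_n^*$, because the involution is nonsingular on $T_2$. By Lemma \ref{second}, $\tilde G_n$ is tight on $\{\im\xi>A\}$.

By the theorems of Prokhorov and Skorokhod, we may realize these variables on one probability space so that almost surely
\[
(\theta_n,\Psi_n,u_n,\tilde F_n,\tilde G_n,F_n^*)\to(\theta,\Psi,u,F,G,F^*).
\]
Here $u$ is entire and $F=e^{i\xi}u\circ\Psi$. Given $\theta$, the map $\Psi$ has law $Q_\theta$. The triple $(\Psi,F,G)$ is stationary given $\theta$, since translation by $x$ corresponds to replacing $\theta$ by $\theta+x/n$.

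All $\theta_n$ have law $m$. By Lusin's theorem, if functions $\phi_n$ on $\T$ converge in measure to $\phi$, then $\phi_n(\theta_n)\to\phi(\theta)$ in probability, and almost surely along a subsequence. We use this without further mention, and we write $v,a$ for $v(\theta),a(\theta)$.

\medskip\noindent\emph{2. Step: Mean values.}
By Fatou's lemma, $\EE[v|F(0)|^2]\le2$ and $\EE|G(\xi)|\le C$. The function $D(\theta_n+\cdot/n)\tilde F_n$ is the Poisson integral of its boundary values. By \eqref{H2}, the part $|x|>R$ of this integral has expectation $O(1/R)$. Moreover $D(\theta_n+\cdot/n)\to D(\theta)\ne0$ in probability, both in $L^2_{\rm loc}(\R)$ and at each point of $\HH$. Hence $F$ is the Poisson integral of its boundary values. In the same way, $G$ is the Poisson integral of its values on $\im\xi=A+1$.

By Birkhoff's theorem and \eqref{avg}, $F$ and $G$ tend to their mean values $F_\infty$ and $G_\infty$. The Poisson formulas also show that they are $O(1+|\xi|^2)$ for $\im\xi\ge1$ and $\im\xi\ge A+2$, respectively.

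Let $z\in\Omega$ and $y>0$. By subharmonicity, $\log|p_n(z)/\Phi(z)^n|$ is at most the integral of $\log|F_n(\theta+iy/n)|$ against a Poisson kernel, which converges uniformly to $\pi_z$. The positive parts are uniformly integrable. So we can apply Fatou's lemma, first for $n\to\infty$ and then for $y\to\infty$. Treating $G_n$ in the same way, we get
\begin{equation}\label{logs}
\limsup_n\log\Big|\frac{p_n(z)}{\Phi(z)^n}\Big|\le\EE[\pi_z(\theta)\log|F_\infty|],\qquad \log W\le\EE\log|G_\infty|.
\end{equation}
For $z=\infty$, the first inequality reads $-\log W\le\EE\log|F_\infty|$. In particular $F_\infty\ne0$ almost surely.

\medskip\noindent\emph{3. Step: $F$ is admissible almost surely on $\{\theta\in T_1\}$.}
On $\{g_\Psi\ge1\}$ the bound in \eqref{adm} follows from the second step and \eqref{growth}. Consider the domain $U=\{g_\Psi<1\}$ and the point $z_1=\Psi(2i)\notin\overline U$. For suitable $C$ and $k$, the subharmonic function
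\[
w(z)=\log|u(z)|-k\log|z-z_1|-C
\]
is nonpositive on $\partial U$. We have to show that $w\le0$ in $U$.

Since $a=0$, Lemma \ref{geom}(ii) shows that each compact subset of $U$ eventually lies in the rescaled domain $\{z:g(\gamma(\theta_n)+\rho z)<1/n\}$. By \eqref{bal} and Fatou's lemma, almost surely
\[
\inf_{\lambda\in\N}\ \liminf_n h_{n,1,\lambda}(\gamma(\theta_n))=0.
\]
Harnack's theorem therefore gives, for each $\varepsilon>0$, a number $\lambda$ and a harmonic function $h\ge0$ in $U$ with $h(0)<\varepsilon$ and $\log|u|\le\lambda+h$. The function $w-h$ is bounded above and has nonpositive upper limits at all finite boundary points. By the extended maximum principle, $w\le h$. As $\varepsilon\to0$, Harnack's inequality gives $h\to0$, so $w\le0$.

\medskip\noindent\emph{4. Step: The extremal problem.}
We first show that $G$ satisfies \eqref{dual} with
\[
q(x)=v\,\overline{u(\Psi(x))}=v\,e^{ix}\overline{F(x)}.
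\]
Suppose $\theta_n\in J_\pm$, and let $\mu_n$ be the image of $2\pi n\mu^\pm$ under $x\mapsto n(x-\theta_n)$. The function $H_n(z)=n\rho e^{-in\theta_n}C_n(\gamma(\theta_n)+\rho z)$ satisfies
\[
H_n(\Psi_n(\xi))\Psi_n'(\xi)=e^{i\xi}\tilde G_n(\xi),\qquad H_n^{(N-1)}(z)=\frac{(N-1)!}{2\pi i}\int\frac{\overline{u_n(\Psi_n(x))}}{(\Psi_n(x)-z)^N}\,d\mu_n(x).
\]
By Lebesgue's differentiation theorem, $\mu_n\to v\,dx$ vaguely. This is where the singular part disappears. For $z=\Psi_n(\xi)$ with $\xi$ fixed, Lemma \ref{geom}(i) bounds the kernel by $C/(1+x^2)$. By Fubini's theorem,
\[
\EE\int_{|x|>R}x^{-2}|u_n(\Psi_n(x))|\,d\mu_n(x)\le\frac CR\int|p_n|\,d\mu\le\frac CR\,\mu(\Gamma)^{1/2}.
\]
So we may pass to the limit, which gives \eqref{dual}.

Define $c=1$ if $\Psi$ is flat, and $c=\M|F|^2/|F_\infty|^2\ge1$ otherwise. We claim that
\begin{equation}\label{key}
G_\infty=v\,c\,\overline{F_\infty},\qquad \EE[\log c\mid\theta]=\cE(Q_\theta).
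\end{equation}
If $\Psi$ is flat, \eqref{dual} reads
\[
\Big(i+\frac d{d\xi}\Big)^{N-1}G(\xi)=\frac{(N-1)!}{2\pi i}\int_\R\frac{e^{i(x-\xi)}}{(x-\xi)^N}\,v\overline{F(x)}\,dx.
\]
The kernel is integrable, with integral $i^{N-1}$. Taking mean values along a horizontal line gives $G_\infty=v\overline{F_\infty}$.

If $\Psi$ is not flat, then almost surely $\theta\in T_1$ by Lemma \ref{geom}(iii), and $\Psi$ is not degenerate by regularity. By the third step, Lemma \ref{pair} applies and gives $v\,\M|F|^2=F_\infty G_\infty$. This proves the first identity in \eqref{key}.

For the second, fix a typical $\theta$. The function that equals $1$ if $\Psi$ is flat and $F/F_\infty$ otherwise is a competitor in \eqref{cell}. Hence $\cE(Q_\theta)\le\EE[\log c\mid\theta]$.

Conversely, let $(\Psi,\hat F)$ be any competitor. Couple it with $(\Psi,F,G)$ so that $\hat F$ and $(F,G)$ are conditionally independent given $\Psi$. The result is again stationary, so $\hat F\overline F$ has a mean value. The function $\hat F$ is polynomially bounded in $\overline\HH$ and has bounded averages on $\R$. By Smirnov's theorem it is a Poisson integral, and so it tends to $1$. If $\Psi$ is not flat, Lemma \ref{pair} gives $v\,\M(\hat F\overline F)=G_\infty=v\,c\,\overline{F_\infty}$. By the Cauchy--Schwarz inequality,
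\[
c^2|F_\infty|^2\le\M|\hat F|^2\cdot\M|F|^2=\M|\hat F|^2\cdot c\,|F_\infty|^2.
\]
Thus $\M|\hat F|^2\ge c$. This is also true if $\Psi$ is flat, since then $c=1$. So \eqref{key} holds.

\medskip\noindent\emph{5. Step: The two sides share the norm.}
We show that
\begin{equation}\label{energy}
\EE[v\,c\,|F_\infty|^2]\le1.
\end{equation}
The sets $T_1\cap J_+$, $T_1\cap J_-$ and $T_2\cap J_+$ have disjoint images under $\gamma$. Since $\int|p_n|^2d\mu=1$, Fatou's lemma and the ergodic theorem give
\[
\EE[v\,\M|F|^2;\,\theta\in T_1]+\EE[v\,\M|F|^2;\,\theta\in T_2\cap J_+]\le1.
\]
In the first term, $\M|F|^2\ge c|F_\infty|^2$.

On $T_2$ we have $c=1$ and $v(\theta^*)a(\theta)=v(\theta)$. So the involution carries $v\,dm$ on $T_2\cap J_+$ to $v\,dm$ on $T_2\cap J_-$. Consequently $F^*$, weighted by $v1_{T_2\cap J_+}$, has the same law as $F$, weighted by $v1_{T_2\cap J_-}$. This holds for each $n$ and passes to the limit. In particular $\M F^*$ exists, and
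\[
\EE[v|\M F^*|^2;\,\theta\in T_2\cap J_+]=\EE[v|F_\infty|^2;\,\theta\in T_2\cap J_-].
\]
For real $s$ we have $F_n(s^*)=e^{in(s^*-s)}F_n(s)$. Taking $s=\theta_n+x/n$ and passing to the limit, we find on $\{\theta\in T_2\}$ that
\[
F^*(-ax)=\eta\,e^{-i(1+a)x}F(x),
\]
where $|\eta|=1$ and $\eta$ does not depend on $x$. The functions $1$ and $e^{i(1+a)x}$ are orthonormal with respect to $\M$. Bessel's inequality gives $\M|F|^2\ge|F_\infty|^2+|\M F^*|^2$. Hence the second term above is at least $\EE[v|F_\infty|^2;\theta\in T_2]$, and \eqref{energy} follows.

\medskip\noindent\emph{6. Step: Conclusion for $z_0=\infty$.}
By \eqref{key}, $F_\infty G_\infty=vc|F_\infty|^2>0$. By \eqref{logs}, Jensen's inequality and \eqref{energy},
\[
0\le\EE\log(F_\infty G_\infty)\le\log\EE[F_\infty G_\infty]\le0.
\]
So equality holds throughout. Thus $vc|F_\infty|^2=1$ almost surely, and $\EE\log|F_\infty|=-\log W$. With \eqref{key}, this yields
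\[
2\log W=\EE\log(vc)=\int_\T\big(\log v+\cE(Q_\theta)\big)\,dm.
\]
This is \eqref{main}, and it shows that $\cE(Q_\theta)$ is integrable.

Let $\mathcal F$ be the outer function in $\Omega$ with $|\mathcal F\circ\gamma|^2=e^{-\cE(Q_\theta)}/v$ and $\mathcal F(\infty)>0$. Then $\mathcal F(\infty)=1/W$. By \eqref{H2}, the functions $p_n/\Phi^n$ are locally bounded in $\Omega$. By \eqref{logs}, every limit function has modulus at most $|\mathcal F|$, and its value at $\infty$ is $1/W$. The maximum principle shows that $p_n/\Phi^n\to\mathcal F$. This is Theorem \ref{thm2} for $z_0=\infty$.

\medskip\noindent\emph{7. Step: General $z_0$ and $\mu$.}
Let $z_0$ be finite and let $\mu$ satisfy the Szeg\H o condition. Since $\gamma_{\theta,1/(n-j)}=\delta_{n/(n-j)}\gamma_{\theta,1/n}$, the arc has the same scenery along $\Lambda-j$ for each fixed $j$. Hence $p_{n-j}/\Phi^{n-j}\to\mathcal F$ as $n\to\infty$ in $\Lambda$. For $K_n(z,z_0)=\sum_{k\le n}p_k(z)\overline{p_k(z_0)}$, dominated convergence gives, locally uniformly in $\Omega$,
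\[
\frac{K_n(z,z_0)}{\big(\Phi(z)\overline{\Phi(z_0)}\big)^n}\to\frac{\mathcal F(z)\overline{\mathcal F(z_0)}}{1-1/\big(\Phi(z)\overline{\Phi(z_0)}\big)}.
\]
Now $\lambda_n(\mu,z_0)=1/K_n(z_0,z_0)$ and $P_{n,\mu,z_0}=K_n(\cdot,z_0)/K_n(z_0,z_0)$. The function $(1-1/(\Phi\,\overline{\Phi(z_0)}))^{-1}$ is outer, and its squared boundary modulus is a constant multiple of $\pi_{z_0}$. Both theorems now follow from the identities
\[
v=\pi_{z_0}\,(f_{z_0}\circ\gamma)\,r_{z_0},\qquad \int_\T\log\pi_{z_0}\,dm_{z_0}=-\log\big(1-|\Phi(z_0)|^{-2}\big).
\]
Finally, suppose that $\mu$ violates the Szeg\H o condition. Then $W_{2,n}(\mu,z_0)\le W_{2,n}(\mu+\varepsilon\omega_{z_0},z_0)$, and $\nu(\mu+\varepsilon\omega_{z_0},z_0)\to0$ as $\varepsilon\to0$ by monotone convergence. So both sides of \eqref{main} vanish.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop}}]
If $\Psi\in\cP$, then $(\Psi''/\Psi')(x+i)\to0$ as $x\to\infty$. By Poincar\'e recurrence, under a stationary law almost every $\Psi\in\cP$ satisfies $\Psi''\equiv0$ and is flat. To prove regularity, it is therefore enough to show that almost every degenerate $\Psi$ lies in $\cP$.

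(i) Since $\delta_2\gamma_{\theta,1/(2n)}=\gamma_{\theta,1/n}$, almost every $Q_\theta$ is invariant under $\delta_2$. By recurrence, almost every $\Psi$ is a limit point of $\delta_{2^j}\Psi$. If it is degenerate, it lies in $\cP$.

(ii) By the theorem of F.~and M.~Riesz, $\gamma'$ has a finite nonzero nontangential limit at a.e.\ $\theta$. At such a point, $\gamma_{\theta,t}$ tends to the flat map.

(iii) Let $d$ be the distance to $\cP$ in a metric for $C(\overline\HH)$. For $\varepsilon>0$ and $1<T<R$, consider the open set
\[
O(\varepsilon,T,R)=\{\Psi:\ d(\Psi)>\varepsilon,\ \ d(\delta_L\Psi)<\varepsilon\text{ for all }L\in[T,R]\}.
\]
If $\gamma_{\theta,1/n}$ and $\gamma_{\theta,1/n'}$ both belong to it, then $n'/n\notin[T,R]$. So for each $\theta$, the sum of $1/n$ over such $n$ in an interval $[R^l,R^{l+1})$ is at most $1+\log T$. Integrating over $\theta$, we see that the numbers $m\{\theta:\gamma_{\theta,1/n}\in O(\varepsilon,T,R)\}$ have upper logarithmic mean at most $(1+\log T)/\log R$.

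Let $(\varepsilon_j,T_j)$ list every rational pair infinitely often. Choose $R_j$ so large that, with $O_j=O(\varepsilon_j,T_j,R_j)$, the set
\[
B_j=\big\{n:\ m\{\theta:\gamma_{\theta,1/n}\in O_j\}>1/j\big\}
\]
has upper logarithmic density less than $\eta2^{-j}$. After deleting finitely many elements from $B_j$, we have $\sum_{n\in B_j,\,n\le M}1/n\le\eta2^{-j}\log M$ for all $M\ge2$. Then $\Lambda_\eta=\N\setminus\bigcup_jB_j$ has lower logarithmic density at least $1-\eta$.

A scenery along a subset of $\Lambda_\eta$ satisfies $\int Q_\theta(O_j)\,dm\le1/j$, since $O_j$ is open. Hence, for each rational pair $(\varepsilon,T)$, the set $\bigcap_RO(\varepsilon,T,R)$ is null. Every degenerate $\Psi\notin\cP$ lies in one of these sets.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
We work on $J_+$; the other side is treated in the same way. Fix a compact interval $I\subset J_+$.

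\medskip\noindent\emph{1. Step: Every blow-up contains a copy of $\gamma(I)$.}
A \emph{piece} is a subarc $S\Gamma$, where $S$ is a composition of the given similarities that preserves both the orientation of the plane and the direction of $\Gamma$. Every subarc of diameter $d$ contains a piece of diameter at least $cd$. Indeed, the subarc contains a point at distance at least $d/5$ from its endpoints. This point lies in the image of $\Gamma$ under a composition, with diameter less than $d/5$ and comparable to $d$. At most two further similarities correct the orientation and the direction.

Since $\Gamma$ is a quasi-arc, the distance from $S\gamma(I)$ to $\Gamma\setminus S\Gamma$ is at least a constant times the diameter of $S\Gamma$. So there is a convex neighbourhood $V$ of $I$, symmetric about $\R$, such that $S\gamma(V\cap\HH)$ misses $\Gamma$ for every piece. Therefore
\[
S\circ\gamma=\gamma\circ h_S\qquad\text{on }V\cap\overline\HH.
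\]
By reflection $h_S$ is univalent in $V$, and it maps $I$ increasingly into $J_+$.

Let $X\subset\cS$ be the set of limit points of $\gamma_{\theta,t}$ as $t\to0$ and $\operatorname{dist}(\theta,I)\to0$. It is compact and invariant under $\tau_x$ and $\delta_L$. For such $\theta$ and $t$, choose a piece $S\Gamma\subset\gamma([\theta,\theta+t])$ of comparable diameter. By quasisymmetry, $h_S(I)\subset[\theta,\theta+t]$ has length comparable to $t$. By Koebe's theorem, $(h_S-\theta)/t$ stays in a compact family $\mathcal H$ of univalent maps on $V$ that are real and increasing on $I$. In the limit, every $\Psi\in X$ satisfies
\begin{equation}\label{copy}
\Psi\circ h=S\circ\gamma\qquad\text{on }V\cap\overline\HH
\end{equation}
for some $h\in\mathcal H$ and some affine map $S$. The arc $\gamma(I)$ contains a piece, so it is not a segment. Hence no $\Psi\in X$ is flat.

\medskip\noindent\emph{2. Step: Convergence of the scenery.}
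Let $\Theta$ be a bounded, uniformly continuous function of the restriction of a map to a fixed half-disc. Such functions determine weak convergence. Write $\Theta[\Xi](x,s)=\Theta(\Xi_{x,e^{-s}})$. The blow-ups are equicontinuous, so these functions are equicontinuous in large $s$. For the same reason, for affine $S$,
\begin{equation}\label{chain}
\Theta[S\circ\Xi\circ h](x,s)-\Theta[\Xi]\big(h(x),s-\log h'(x)\big)\to0\qquad(s\to\infty).
\end{equation}
This holds uniformly for $x\in I$, $h\in\mathcal H$ and $\Xi\in\cS$. It also holds for $\Xi=\gamma$ and any fixed analytic increasing $h$ with nonzero derivative and values in $J_+$.

Choose an ergodic stationary measure $Q$ on the compact set $X$, and a point $\Psi\in X$ that is generic for $Q$ in both time directions. For each $s$, as $L\to\infty$,
\[
\Theta[\delta_L\Psi](x,\log L+s)=\Theta(\delta_{e^{-s}}\tau_{Lx}\Psi)\ \rightharpoonup\ \beta(s):=\int\Theta\circ\delta_{e^{-s}}\,dQ,
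\]
weakly as a function of $x$. The function $\beta$ is continuous.

Let $s_j\to\infty$ be arbitrary. Apply \eqref{copy} to $\delta_{e^{s_j}}\Psi$, with maps $h_j\in\mathcal H$. Along a subsequence, $h_j\to h$ and $\delta_{e^{s_j}}\Psi\to\Psi_*$, with $\Psi_*\circ h=S_*\circ\gamma$ for an affine map $S_*$. We use \eqref{chain}, change variables and approximate by step functions. This gives, for every continuous function $s(x)$,
\begin{equation}\label{weak}
\Theta[\gamma](x,s_j+s(x))\ \rightharpoonup\ \beta\big(s(x)-\log h'(x)\big)\qquad\text{weakly on }I.
\end{equation}

We claim that $\beta$ is constant. Take a piece $S\Gamma\subset\gamma(I)$, so that $h_S(I)\subset I$. Applying \eqref{chain} and \eqref{weak} to the identity $S\circ\gamma=\gamma\circ h_S$, we find
\[
\beta\big(s-\log h'(x)\big)=\beta\big(s-\log(h\circ h_S)'(x)\big)\qquad(s\in\R,\ x\in I).
\]
If $\beta$ is not constant, its periods form a discrete group. Then $(h\circ h_S)'/h'$ is constant on $I$, so $h\circ h_S=\ell_S\circ h$ for a real affine map $\ell_S$. It follows that $\Psi_*\circ\ell_S=S_*SS_*^{-1}\circ\Psi_*$ on $h(I)$, and hence on $\HH$. So the differential $(\Psi_*''/\Psi_*')\,d\xi$ is invariant under $\ell_S$.

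Two disjoint pieces give two contractions $\ell_S$ with different fixed points. Their commutator is a nontrivial translation, and its conjugates include arbitrarily short translations. Thus $\Psi_*''/\Psi_*'$ is constant, and invariance under a contraction makes it zero. This is impossible, because $\Psi_*\in X$ is not flat.

Hence $\beta\equiv\int\Theta\,dQ$. Since $(s_j)$ was arbitrary, \eqref{weak} shows that
\begin{equation}\label{mix}
\Theta[\gamma](x,s+s(x))\ \rightharpoonup\ \int\Theta\,dQ\qquad\text{weakly on $I$, as }s\to\infty.
\end{equation}
The limit cannot depend on $I$. So $\Gamma$ has a scenery along $\N$, equal to a fixed law $Q_\pm$ on $J_\pm$.

\medskip\noindent\emph{3. Step: The constants.}
The scenery is regular by Proposition \ref{prop}(i). It gives no mass to the flat map, so $m(T_2)=0$ by Lemma \ref{geom}(iii), and $r_{z_0}=1$ a.e. Theorem \ref{thm1} now gives the asserted formula with $\kappa_\pm=e^{\cE(Q_\pm)}$.

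Suppose that $\cE(Q_+)=0$, and apply \eqref{key} with $\mu=\omega_\infty$. Then $\M|F|^2=|F_\infty|^2$ almost surely on $\{\theta\in J_+\}$. By stationarity, $F\equiv F_\infty\ne0$. Thus $\Psi(\R)$ lies in a level set of $|u|$ for a nonconstant entire function $u$. By \eqref{copy}, $\gamma(I)$ contains an analytic subarc. That subarc contains arbitrarily small pieces, all similar to $\Gamma$, which forces $\Gamma$ to be a segment. This contradiction shows that $\kappa_+>1$, and likewise $\kappa_->1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm4}}]
For $\epsilon\in\{0,1\}^\N$ we construct an arc $\Gamma_\epsilon$, starting from $[0,1]$. In the $j$-th stage, every segment is cut into four equal segments if $\epsilon_j=0$. If $\epsilon_j=1$, every segment is replaced by the four segments of the von Koch generator, with the tip on its left. The limit $\Gamma_\epsilon$ is a side of one of the snowflake curves of \cite{Roh}. These are quasicircles, so $\Gamma_\epsilon$ is a quasi-arc. Let $J_+(\epsilon)$ be the side on which $\gamma$ runs from $0$ to $1$.

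The natural parametrization of $\Gamma_\epsilon$ depends continuously on $\epsilon$ in the uniform norm. Rad\'o's theorem \cite[Theorem 2.11]{Pom} says that uniform convergence of parametrized Jordan curves implies uniform convergence of their normalized Riemann maps. We apply it after opening the arcs with the inverse Joukowski map. It follows that $\gamma$ and the intervals $J_\pm(\epsilon)$ depend continuously on $\epsilon$. So does the law $L_n(\epsilon)$ of $(\theta,\gamma_{\theta,1/n})$, for each $n$.

Let $L^0$ be the law corresponding to the flat scenery. Let $L^1(\epsilon)$ correspond to the scenery that equals $Q_\pm$ on $J_\pm(\epsilon)$, where $Q_\pm$ are the laws of the von Koch arc. Then $L^1$ is also continuous in $\epsilon$.

If $\epsilon$ is eventually $0$, then $\Gamma_\epsilon$ is polygonal and $L_n(\epsilon)\to L^0$. If $\epsilon$ is eventually $1$, then $\Gamma_\epsilon$ consists of finitely many directly similar copies of the von Koch arc. Along the interior of each copy, its map $\gamma$ differs from that of the von Koch arc by a similarity and an analytic change of variable. So $L_n(\epsilon)\to L^1(\epsilon)$ by \eqref{chain} and \eqref{mix}. Hence, in the Prokhorov metric, the sets
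\[
\{\epsilon:\ \operatorname{dist}(L_n(\epsilon),L^0)<1/k\text{ for some }n>k\},\qquad
\{\epsilon:\ \operatorname{dist}(L_n(\epsilon),L^1(\epsilon))<1/k\text{ for some }n>k\}
\]
are open and dense for every $k$. By Baire's theorem, some $\epsilon$ lies in all of them.

The arc $\Gamma=\Gamma_\epsilon$ has the flat scenery along one subsequence and the von Koch scenery along another. Both are regular. By Theorem \ref{thm1}, the sequence $W_{2,n}(\mu,z_0)^2$ has the two limit points
\[
\nu(\mu,z_0)\qquad\text{and}\qquad\kappa_+^{\,\omega_{z_0}^+(\Gamma)}\,\kappa_-^{\,\omega_{z_0}^-(\Gamma)}\,\nu(\mu,z_0).
\]
They differ whenever $\mu$ satisfies the Szeg\H o condition.
\end{proof}

\end{document}
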